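\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\bC}{\mathbf{C}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}

\begin{document}

\title[Optimal constants for polynomial curves]{Dimension-free endpoint $L^p\to L^q$ bounds, optimal in the degree, for integration along polynomial curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that convolution with affine arclength measure on a polynomial curve of degree $N$ in $\R^d$ has endpoint norm at most $4000N$. Up to an absolute factor, this is best possible for all $N\ge d\ge2$. As $d\to\infty$, the optimal coefficient of $N$ tends to $\pi/2$, both for fixed $1<p<\infty$ and for characteristic functions at the endpoint.
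\end{abstract}

\maketitle

\section{Introduction}

Let $d\ge2$ and $D:=d(d+1)/2$. A polynomial $P:\R\to\R^d$ carries the affine arclength measure
\[
d\sigma_P:=\lambda_P\,dt,\qquad \lambda_P:=|L_P|^{1/D},\qquad L_P:=\det(P',\dots,P^{(d)}),
\]
and we consider the operator
\[
T_Pf(x):=\int_\R f(x-P(t))\,d\sigma_P(t).
\]
Put $p_d:=\frac{d+1}2$ and $q_d:=\frac d{d-1}p_d$. We call $(p,q)$ \emph{admissible} if $q_d'\le p\le p_d$ and $\frac1p-\frac1q=\frac1D$. For such pairs let
\[
\bC_p(d,N):=\sup_{\deg P\le N}\|T_P\|_{L^p\to L^q}.
\]
Stovall \cite{Sto} proved that this number is finite for $d\ge4$, endpoints included. The cases $d=2$ and $d=3$ are due to Oberlin \cite{Ob} and to Dendrinos, Laghi, and Wright \cite{DLW}. Our purpose is to determine its size. (It vanishes when $N<d$.)

\begin{theorem}\label{thm:main}
For all $N\ge d\ge2$ and all admissible $(p,q)$, including $(p_d,q_d)$ and $(q_d',p_d')$,
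\[
\tfrac1{50}N\le\bC_p(d,N)\le4000\,N.
\]
\end{theorem}

Thus the constant in the Lebesgue space estimate of \cite{Sto} can be taken independent of the dimension, and it grows linearly with the degree. By positivity, the upper bound persists if the integral is restricted to an interval. In high dimensions we can also find the coefficient of $N$.

\begin{theorem}\label{thm:sharp}
There is an absolute constant $C$ such that, for $\deg P\le N$ and every Borel set $E\subset\R^d$,
\begin{equation}\label{eq:restricted}
\|T_P\chi_E\|_{q_d}\le\Big(\frac\pi2+\frac{C\log d}{d^{1/3}}\Big)N\,|E|^{1/p_d}.
\end{equation}
No smaller number can replace $\pi/2$. Moreover, for each fixed $1<p<\infty$,
\[
\lim_{d\to\infty}\ \sup_N\frac{\bC_p(d,N)}N=\frac\pi2 .
\]
\end{theorem}

\begin{theorem}\label{thm:moment}
Let $Sf(x):=\int_\R f(x-(t,t^2,\dots,t^d))\,dt$. Then
\[
d^{-5/2}(2\pi)^{p_d-1}\le\|S\|_{L^{p_d}\to L^{q_d}}^{p_d}\le d\,(2\pi)^{p_d-1},
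\]
so the endpoint norm of $S$ tends to $2\pi$ as $d\to\infty$. If $1<p<\infty$ is fixed and $(p,q)$ is admissible, then $\|S\|_{L^p\to L^q}\to4$.
\end{theorem}

Two questions remain open here. We do not identify the asymptotically best coefficient of $N$ at the endpoint for general functions, and we do not estimate the constants in the Lorentz space refinements of \cite{Sto}.

We turn to earlier work. For the moment curve in all dimensions, the restricted weak-type endpoint is due to Christ \cite{ChCCC} and the strong-type endpoint to Stovall \cite{StoCCC}. The articles \cite{DLW,Sto} combine Christ's combinatorial method with a decomposition and a Jacobian inequality of Dendrinos and Wright \cite{DW}. Later extensions cover certain non-polynomial curves \cite{DS} and operators without translation invariance \cite{CDSS}. To our knowledge, the order of growth of $\bC_{p_d}(d,N)$ in the two parameters is not determined in the literature. The norm of $S$ is known when $d=2$, by work of Christ \cite{ChExt} and Drouot \cite{Dr}, and Biswas \cite{Bis} has studied its extremizers when $d>2$.

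The work closest to ours in method is that of Gressman \cite{Gr}. Using Guth's visibility lemma \cite{Guth}, he reduced a large class of $L^p$ improving inequalities to testing conditions, with unspecified dimensional constants. We adopt this reduction, and the quantity $\cA(P)$ below is his testing integral. To obtain an explicit constant, we use the complex Monge--Amp\`ere equation in place of the visibility lemma. Monge--Amp\`ere equations have recently replaced the polynomial method in related problems; see \cite{KBL}, including its account of Hu's work on joints. Our passage from $\C^d$ to $\R^d$ is suggested by a formula of Bedford and Taylor \cite{BT}.

The main new ingredients are two inequalities for Wronskians, Lemmas~\ref{lem:wronskian} and~\ref{lem:sublevel}. The first is related to Pekarskii's Bernstein inequalities for rational functions \cite{Pek}, whose constants depend on the order of the derivative. The proof of the second uses a constrained energy problem of the kind introduced by Rakhmanov \cite{Rak}, together with a comparison of Dirichlet integrals in the manner of Nehari \cite{Neh}.

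\subsection*{Notation}
Except in Section~\ref{sec:kakeya}, the letter $C$ and the symbol $O(\cdot)$ refer to absolute constants. We set $D':=D-d=d(d-1)/2$. For a Lebesgue exponent, a prime denotes the dual exponent. The upper half-plane is $\HH$, and the potential of a measure $\eta$ is $U^\eta(z):=\int\log|z-x|\,d\eta(x)$.

\section{Preliminary observations and a theorem of Yau}

We always assume that $L_P\not\equiv0$ and that functions to which $T_P$ is applied are nonnegative and Borel. The measure $\sigma_P$ does not depend on the parametrization, and $T_P^*=T_{-P}$. For admissible exponents, the norm of $T_P$ is unchanged when an invertible affine map of $\R^d$ is applied to $P$.

Suppose that $P([-1,1])\subset[-1,1]^d$, and let $E=[-d^2-1,d^2+1]^d$. Then $T_P\chi_E\ge\sigma_P([-1,1])$ on $[-d^2,d^2]^d$. Hence, for admissible $(p,q)$,
\begin{equation}\label{eq:box}
\|T_P\chi_E\|_q\ge\theta_d\,\sigma_P([-1,1])\,|E|^{1/p},\qquad
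\theta_d:=e^{-1/d}(2d^2)^{-2/(d+1)}.
\end{equation}
Note that $\theta_d\ge\frac18$ and $\theta_d\to1$.

Next let $v:\R\to\R^d$ be a polynomial, with Wronskian $W_v:=\det(v,v',\dots,v^{(d-1)})$. Fix $t$ with $W_v(t)\ne0$. Apply the Gram--Schmidt process to $v(t),\dots,v^{(d-1)}(t)$, and let $Q_0,\dots,Q_{d-1}$ be the coordinates of $v$ in the resulting orthonormal basis. Then $|Q_k|\le|v|$ on $\R$, and the Taylor expansion of $Q_k$ at $t$ begins with a term $c_k(t)(z-t)^k$, where $c_k(t)>0$. Furthermore,
\begin{equation}\label{eq:GS}
c_0(t)=|v(t)|,\qquad |W_v(t)|=\prod_{k=0}^{d-1}k!\,c_k(t).
\end{equation}

For a real function $u$ on $\C^d$, write $\mathsf Hu:=(4\,\partial^2u/\partial z_j\partial\bar z_k)_{j,k}$.

\begin{theorem}[Yau \cite{Yau}]\label{thm:Yau}
Let $0\le\rho\in C_c^\infty(\C^d)$ and $\int\rho<1$. There is a smooth function $u$ on $\C^d$ such that $u-\frac12\log(1+|z|^2)$ is bounded, $\mathsf Hu$ is positive definite, and
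\[
\det\mathsf Hu\ge\frac{(2\pi)^d}{d!}\rho .
\]
\end{theorem}

This is a special case of the Calabi conjecture. The Fubini--Study form $\Omega=\frac i{2\pi}\partial\bar\partial\log(1+|z|^2)$ has $\int\Omega^d=1$. Yau's theorem gives a smooth function $\varphi$ on $\C\mathbb P^d$ such that $\Omega+\frac i\pi\partial\bar\partial\varphi$ is positive and has $d$-th power $\rho\,dV+(1-\int\rho)\Omega^d$. Take $u=\frac12\log(1+|z|^2)+\varphi$, and note that $(\frac i\pi\partial\bar\partial u)^d=d!(2\pi)^{-d}\det\mathsf Hu\,dV$.

\section{Reduction of Theorems \ref{thm:main} and \ref{thm:sharp} to three lemmas}

\begin{lemma}\label{lem:kakeya}
Let $\deg P\le N$, let $I$ be a bounded interval, and let $F\ge0$ be an integrable Borel function on $\R^d$ with bounded support. Suppose that $\Theta\ge0$ is measurable and that
\[
\Theta(x)\le\int_IF(x-P(t))\,|AP'(t)|\,dt
\]
for all $x\in\R^d$ and all $A\in SL_d(\R)$. Then $\|\Theta\|_{d/(d-1)}\le(d!)^{1/d}N\|F\|_1$.
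\end{lemma}

\begin{lemma}\label{lem:wronskian}
If $v:\R\to\R^d$ is a nonzero polynomial of degree $n$, then
\[
\int_\R\Big(\frac{|W_v|}{|v|^d}\Big)^{1/D'}dt\le2000\,n .
\]
\end{lemma}

\begin{lemma}\label{lem:sublevel}
If $\deg P\le N$, then
\[
\sigma_P\{t:|P'(t)|\le\lambda_P(t)\}\le\Big(\frac\pi2+\frac{C\log d}{d^{1/3}}\Big)N .
\]
\end{lemma}

In applying Lemma~\ref{lem:kakeya} we first restrict $t$ to a bounded interval and $f$ to a bounded set. Monotone convergence removes both restrictions.

\begin{proof}[Proof of Theorem \ref{thm:main}]
Define
\[
\cA(P):=\sup_{A\in SL_d(\R)}\int\lambda_P^{p_d'}|AP'|^{1-p_d'}\,dt
=\sup_{A\in SL_d(\R)}\int\Big(\frac{|L_P|}{|AP'|^d}\Big)^{1/D'}dt .
\]
By H\"older's inequality, for every $A\in SL_d(\R)$,
\[
T_Pf(x)^{p_d}\le\cA(P)^{p_d-1}\int f(x-P(t))^{p_d}|AP'(t)|\,dt .
\]
Lemma~\ref{lem:kakeya} therefore gives
\begin{equation}\label{eq:testing}
\|T_P\|_{L^{p_d}\to L^{q_d}}^{p_d}\le(d!)^{1/d}N\,\cA(P)^{p_d-1}.
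\end{equation}
Lemma~\ref{lem:wronskian} with $v=AP'$ shows that $\cA(P)\le2000N$. Since $(d!)^{1/d}\le d\le2^{p_d}$, the upper bound holds at $(p_d,q_d)$. Duality and the Riesz--Thorin theorem extend it to all admissible pairs.

For the lower bound, let $\tau$ be the Chebyshev polynomial of degree $m=\lfloor N/d\rfloor$, and let $P=(\tau,\tau^2,\dots,\tau^d)$. As $\tau$ traverses $[-1,1]$ exactly $m$ times,
\[
\sigma_P([-1,1])=2m\Big(\prod_{k=1}^dk!\Big)^{1/D}\ge\frac{m(d+1)}e\ge\frac N{2e}.
\]
Here we used $k!\ge(k/e)^k$ and the convexity of $k\log k$. Now apply \eqref{eq:box}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:sharp}]
\emph{The restricted estimate.} Apply Lemma~\ref{lem:sublevel} to $s^{-p_d'}AP$. We obtain
\begin{equation}\label{eq:sub}
\sigma_P\{|AP'|\le s\lambda_P\}\le\Gamma s^{1/(p_d-1)}\qquad(s>0,\ A\in SL_d(\R)),
\end{equation}
where $\Gamma$ is the bound in that lemma. Rearranging $|AP'|/\lambda_P$ with respect to $\sigma_P$, we see that every Borel set $J\subset\R$ satisfies
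\[
\int_J|AP'|\,dt\ge\int_0^{\sigma_P(J)}(r/\Gamma)^{p_d-1}dr=\frac{\sigma_P(J)^{p_d}}{p_d\Gamma^{p_d-1}} .
\]
Take $J=\{t:x-P(t)\in E\}$ and use Lemma~\ref{lem:kakeya}. This yields
\begin{equation}\label{eq:B}
\|T_P\chi_E\|_{q_d}\le B|E|^{1/p_d},\qquad B^{p_d}:=p_d(d!)^{1/d}N\Gamma^{p_d-1},
\end{equation}
and \eqref{eq:restricted} follows.

\emph{Fixed $p$.} We follow Calder\'on's proof of the Marcinkiewicz theorem \cite{Cal}, keeping track of the constant. Put $a=1/p_d$ and $b=1/q_d'$, and let $d$ be so large that $a<1/p<b$. By \eqref{eq:B} for $P$ and $-P$,
\[
\langle T_P\chi_E,\chi_F\rangle\le B\,k(|E|,|F|),\qquad k(x,y):=\max(x,y)^a\min(x,y)^b .
\]
We have $k(x,y)=\kappa((0,x)\times(0,y))$, where $\kappa$ is the sum of $ab\,k(x,y)\frac{dx\,dy}{xy}$ and the measure $(b-a)x^{a+b}\frac{dx}x$ on the diagonal. The layer cake formula gives
\[
\langle T_Pf,g\rangle\le B\int f^*(x)g^*(y)\,d\kappa(x,y),
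\]
where $f^*,g^*$ are the decreasing rearrangements. With respect to $dx/x$, the $L^p$ norm of $x^{1/p}f^*$ is $\|f\|_p$. The function $x^{1/q'}g^*$ has norm at most $\|g\|_{q'}$ in $L^{q'}$ and in $L^\infty$, hence also in $L^{p'}$. Since $\frac1p+\frac1{q'}=a+b$, Young's inequality on the multiplicative group shows that
\begin{equation}\label{eq:Calderon}
\|T_P\|_{L^p\to L^q}\le\Big(b-a+\frac{ab}{1/p-a}+\frac{ab}{b-1/p}\Big)B .
\end{equation}
The factor in parentheses tends to $1$, because $a\to0$ and $b\to1$.

\emph{Sharpness.} Fix $d$. A monic polynomial of degree $k$ attains modulus at least $2^{1-k}$ on $[-1,1]$. Starting from $\xi_0=0$, we may thus choose $\xi_1,\dots,\xi_d\in[-1,1]$ successively so that $\prod_{0\le i<j\le d}|\xi_i-\xi_j|\ge2^{d-D}$. Let $n_1,\dots,n_d$ be independent, with $n_j$ uniformly distributed among the integers of $[-N,N]$ within $\sqrt N$ of $\xi_jN$. Define $P$ by $P(\cos\theta)=(\cos n_j\theta)_{j=1}^d$. Then $\deg P\le N$ and
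\[
\sigma_P([-1,1])=\int_0^\pi\big|\det\big(n_j^k\cos(n_j\theta+k\pi/2)\big)_{j,k=1}^d\big|^{1/D}d\theta .
\]
When $\theta/\pi$ is irrational, $(n_j\theta)_j$ becomes equidistributed in $(\R/2\pi\mathbb Z)^d$ as $N\to\infty$. So the expectation of $\sigma_P([-1,1])/N$ tends to $\pi$ times the mean over this torus of
\[
\big|\det\big(\xi_j^k\cos(\vartheta_j+k\pi/2)\big)\big|^{1/D}.
\]
Up to a unimodular factor, the last determinant is a polynomial in the variables $e^{2i\vartheta_j}$. Its constant term has modulus $2^{-d}\prod_{0\le i<j\le d}|\xi_i-\xi_j|\ge2^{-D}$. By subharmonicity in each variable, the mean is at least $\frac12$. Thus \eqref{eq:box} bounds the best coefficient of $N$ from below by $\theta_d\pi/2$, for every admissible pair and already for characteristic functions.
\end{proof}

\section{The proof of Lemma \ref{lem:kakeya}}\label{sec:kakeya}

\subsection{Setup}
Fix $0\le G\in C_c^\infty(\R^d)$ with $\|G\|_d<1$, and a probability density $\eta\in C_c^\infty(\R^d)$. Put $\tilde G:=2\pi(d!)^{-1/d}\,G*\eta$. By Fatou's lemma and duality, it suffices to show that
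\begin{equation}\label{eq:goal}
\int\Theta\tilde G\le2\pi N\|F\|_1 .
\end{equation}
We will construct norms $\|\cdot\|_x$ which are large in terms of $\tilde G(x)$, but for which the translates of the curve have length at most about $2\pi N$.

Fix $\psi\in C_c^\infty(\R)$ with $\chi_I\le\psi\le1$, and a ball $X\subset\R^d$ containing the unit neighborhood of $\operatorname{supp}F+P(\operatorname{supp}\psi)$. Let $\eps>0$ be small. In this section $C$ may depend on everything chosen so far except $\eps$.

Let $\rho_\eps$ be a smooth probability density on $\R^d$ supported in $\{|y|\le\eps\}$. Apply Theorem~\ref{thm:Yau} to $\rho(x+iy)=G(x)^d\rho_\eps(y)$. Add a constant to $u$ so that its maximum on the closed unit ball about $c=(3i,\dots,3i)$ is $0$, attained at $z^0$. The maximum principle on complex lines through $c$ gives $u(z)\le\log^+|z-c|$.

Let $|y|\le1$. Then $\Im z_j^0-y_j\in[1,5]$ for each $j$. A smooth subharmonic function of logarithmic growth is bounded above in a half-plane by the Poisson integral of its boundary values. Using this in each variable, we get
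\[
0=u(z^0)\le\int_{\R^d}u(x+iy)\,\Pi(x)\,dx,
\]
where $\Pi$ is a product of Poisson kernels, uniformly comparable to $\prod_j(1+x_j^2)^{-1}$. With the upper bound on $u$, this gives $\int|u(x+iy)|\,\Pi(x)\,dx\le C$. Consequently $\tilde u(z):=\int_{\R^d}u(z-x')\eta(x')\,dx'$ satisfies
\begin{equation}\label{eq:reg}
|\partial_x^\alpha\tilde u(x+iy)|\le C\qquad(x\in X,\ |y|\le1,\ |\alpha|\le2).
\end{equation}

\subsection{The norms}
The real part of $\mathsf H\tilde u$ is $\nabla_x^2\tilde u+\nabla_y^2\tilde u$. It is an average of the matrices $\mathsf Hu(z-x')$ and their conjugates. Since $\det^{1/d}$ is concave on positive Hermitian matrices,
\[
\det(\nabla_x^2\tilde u+\nabla_y^2\tilde u)(x+iy)\ge\tilde G(x)^d\rho_\eps(y).
\]
By \eqref{eq:reg} there is $C_1$, independent of $\eps$, with the following property. For $x\in X$, the function $w_x(y):=\tilde u(x+iy)+C_1|y|^2$ has positive definite Hessian on the unit ball, and $\det\nabla^2w_x\ge\tilde G(x)^d\rho_\eps$ there. As $w_x$ is convex and bounded by $C$, we have $|\nabla w_x|\le C$ for $|y|\le\frac12$. In particular, $|\nabla\tilde u|\le C$ for $x\in X$, $|y|\le\frac12$.

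Let $K_x$ be the convex hull of $\nabla w_x(\{|y|\le\eps\})$. The map $\nabla w_x$ is injective, so $|K_x|\ge\tilde G(x)^d$. Define
\[
\|v\|_x:=\max\{\xi\cdot v:\xi\in K_x-K_x\},
\]
a continuous function of $(x,v)$. By the Brunn--Minkowski inequality, $|K_x-K_x|\ge(2\tilde G(x))^d$. Ball's volume ratio theorem \cite{Ball} states that a symmetric convex body of volume $(2r)^d$ contains the image of the ball of radius $r$ about $0$ under some element of $SL_d(\R)$. Hence there is $A\in SL_d(\R)$, depending on $x$, with $\|v\|_x\ge\tilde G(x)|Av|$ for all $v$. Therefore
\begin{equation}\label{eq:pointwise}
\Theta(x)\tilde G(x)\le\int_IF(x-P(t))\,\|P'(t)\|_x\,dt\qquad(x\in X).
\end{equation}

\subsection{The length of a curve}
By convexity and the gradient bound, $w_x(y)\ge w_x(0)+\xi\cdot y-C\eps$ for $\xi\in K_x$ and $|y|\le1$. Thus
\[
\tilde u(x+iy)+\tilde u(x-iy)-2\tilde u(x)\ge\|y\|_x-C(\eps+|y|^2).
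\]
Fix $x\in\operatorname{supp}F$. Put $s=\sqrt\eps$ and $V(\zeta):=\tilde u(x+P(\zeta))$ for $\zeta\in\C$. On $\operatorname{supp}\psi$ we have $|P(t\pm is)-P(t)\mp isP'(t)|\le Cs^2$, and so
\begin{equation}\label{eq:second}
V(t+is)+V(t-is)-2V(t)\ge s\|P'(t)\|_{x+P(t)}-Cs^2 .
\end{equation}
The function $V$ is subharmonic and $V-N\log^+|\zeta|$ is bounded above. Hence $\int_\C\Delta V\le2\pi N$. Integrating by parts and using \eqref{eq:reg} on the term containing $\psi''$, we find that
\begin{align*}
2\pi Ns&\ge\iint\psi(t)(s-|r|)_+\,\Delta V(t+ir)\,dt\,dr\\
&\ge\int\psi(t)\,[V(t+is)+V(t-is)-2V(t)]\,dt-Cs^2 .
\end{align*}
With \eqref{eq:second}, this gives $\int_I\|P'(t)\|_{x+P(t)}\,dt\le2\pi N+Cs$. Now integrate \eqref{eq:pointwise}, noting that $\Theta=0$ outside $X$. We obtain $\int\Theta\tilde G\le(2\pi N+Cs)\|F\|_1$, and \eqref{eq:goal} follows as $\eps\to0$. \qed

\section{The proof of Lemma \ref{lem:wronskian}}

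\subsection{Setup}
Multiplying $v$ by a scalar polynomial does not change $|W_v|/|v|^d$. So we may assume that $v$ has no real zero. We may also assume that $W_v\not\equiv0$, whence $n\ge d-1$. On $\R$ we can write $|v|=|E|$, where $E(z)=c\prod_{j=1}^n(z-z_j)$, $c>0$, and $\Im z_j<0$. Set
\[
d\nu:=\frac1\pi\sum_{j=1}^n\frac{|\Im z_j|}{|x-z_j|^2}\,dx,\qquad\phi:=\log c+U^\nu .
\]
Then $\nu$ has mass $n$, $\phi=\log|E|$ on $\overline\HH$, and $\phi(\bar z)=\phi(z)$. The maximum principle for $Q_k/E$ shows that the polynomials used in \eqref{eq:GS} satisfy $\log|Q_k|\le\phi$ on $\C$.

For $1\le k\le d-1$, put $\Phi_k(t):=(c_k(t)/|v(t)|)^{1/k}$. By \eqref{eq:GS}, the integrand in the lemma is at most $\prod_{k=1}^{d-1}(k\Phi_k)^{k/D'}$. These exponents add up to $1$. By H\"older's inequality, it is enough to prove that
\begin{equation}\label{eq:Phi}
\int_\R\Phi_k\,dt\le2000\,n/k .
\end{equation}
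We fix $k$ and write $\mu:=\nu/k$.

\subsection{A pointwise estimate}
Let $a\ne t$ be real, let $r=|t-a|$, and for $\Lambda>0$ define
\[
G_\Lambda(z):=\frac12\log^+\frac{\Lambda r|z-a|}{|z-t|^2}.
\]
We claim that
\begin{equation}\label{eq:Jensen}
\Phi_k(t)\le\frac1{r\sqrt\Lambda}\exp\int G_\Lambda\,d\mu .
\end{equation}
Indeed, $G_\Lambda+\log|\cdot-t|$ is the maximum of $\log|z-t|$ and $\frac12\log(\Lambda r|z-a|)$. It is continuous and subharmonic, and it equals $\log|z-t|$ near infinity. It is therefore $U^\omega$ for a compactly supported probability measure $\omega$, and $U^\omega(t)=\log(r\sqrt\Lambda)$. Apply the inequality $\log|\zeta-t|\le U^\omega(\zeta)$ at the zeros $\zeta$ of the polynomial $Q_k(z)/(z-t)^k$. This gives
\begin{align*}
\log c_k(t)\le\int\log\frac{|Q_k(z)|}{|z-t|^k}\,d\omega(z)
&\le\int\phi\,d\omega-k\log(r\sqrt\Lambda)\\
&=\phi(t)+\int G_\Lambda\,d\nu-k\log(r\sqrt\Lambda),
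\end{align*}
which is \eqref{eq:Jensen}.

\subsection{The choice of $a$ and $\Lambda$}
Let $m=\lfloor4n/k\rfloor\ge4$. Choose $a_1<\dots<a_m$ dividing $\R$ into $m+1$ intervals of equal $\mu$-measure; this measure is less than $\frac14$. Put $g_i=a_{i+1}-a_i$ for $i<m$, and $g_m=\infty$. We estimate the integral of $\Phi_k$ over $(a_i,a_i+g_i/2)$. The remaining intervals, which lie to the left of the points $a_i$, are treated by reflection. Define the nonempty finite sets
\[
\Sigma_i:=\big\{\lfloor\log_2|a_l-a_i|\rfloor:l\ne i\big\}\cap(-\infty,\log_2g_i].
\]

Take $a=a_i$ and $t=a+r$, with $0<r<g_i/2$. Let $j=\lfloor\log_2r\rfloor$ and $\ell=\operatorname{dist}(j,\Sigma_i)$. We claim that
\begin{equation}\label{eq:decay}
\Phi_k(t)\le\frac2r\,2^{-\ell/4}Y(r),\qquad Y(r):=\exp\int G_{1/2}\,d\mu .
\end{equation}
If $\ell\le2$, use \eqref{eq:Jensen} with $\Lambda=\frac12$. Otherwise take $\Lambda=2^{\ell-3}$. At a real point $x=a+ru$,
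\[
G_\Lambda(x)=\frac12\log^+\frac{\Lambda|u|}{(u-1)^2},
\]
which vanishes unless $2^{1-\ell}<|u|<2^{\ell-1}$. These inequalities describe two intervals, contained in $\{2^{j-\ell+1}<|x-a|<2^{j+\ell}\}$. No $a_l$ lies in this set. This follows from the definition of $\ell$, since $j<\lfloor\log_2g_i\rfloor\in\Sigma_i$ when $i<m$. The two intervals therefore have total $\mu$-measure at most $\frac12$, and
\[
\int G_\Lambda\,d\mu\le\int G_{1/2}\,d\mu+\tfrac14\log(2\Lambda).
\]
Now \eqref{eq:Jensen} gives \eqref{eq:decay}.

On $\R$, the function $G_{1/2}$ vanishes unless $\frac12<u<2$, and so it vanishes outside $(a,a+g_i)$. Also $G_{1/2}\le\log^+(1/|\log u|)$ for $u>0$. Let $\mu_i$ be the restriction of $\mu$ to $(a,a+g_i)$, normalized to have mass $1$. By Jensen's inequality,
\[
Y(r)\le\int e^{G_{1/2}/4}\,d\mu_i\le\int\max\Big\{1,\Big|\log\frac{x-a}r\Big|^{-1/4}\Big\}\,d\mu_i(x).
\]
So the integral of $Y(r)\,dr/r$ over those $r$ with a given $j$ is at most $\int_{-1/2}^{1/2}|s|^{-1/4}ds<2$. As $\sum_{l\in\mathbb Z}2^{-|l|/4}<12$, summing \eqref{eq:decay} over $j$ gives
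\begin{equation}\label{eq:halfgap}
\int_{a_i}^{a_i+g_i/2}\Phi_k\,dt\le48\,\#\Sigma_i .
\end{equation}

\subsection{Counting scales}
Each $\Sigma_i$ has at most one element $h$ with $2^{h+1}>g_i$. Fix $h\in\mathbb Z$, and consider the indices $i$ for which $h\in\Sigma_i$ and $2^{h+1}\le g_i$. For each of them there is $l<i$ with $2^h\le a_i-a_l<2^{h+1}$. The intervals $[a_l,a_i]$ obtained for different $i$ are disjoint, since each is shorter than $2^{h+1}$ and is followed by a gap of length at least $2^{h+1}$. Each is a union of gaps shorter than $2^{h+1}$. So there are at most $2^{-h}\sum_{l:\,g_l<2^{h+1}}g_l$ such indices. Therefore
\[
\sum_i\#\Sigma_i\le m+\sum_{l<m}\ \sum_{h:\,2^{h+1}>g_l}2^{-h}g_l\le5m .
\]
By \eqref{eq:halfgap} and its reflection, $\int\Phi_k\le480m\le1920n/k$. This proves \eqref{eq:Phi}. \qed

\section{The proof of Lemma \ref{lem:sublevel}}

Let $K=\{|P'|\le\lambda_P\}$. Lemma~\ref{lem:wronskian} already gives $\sigma_P(K)\le2000N$, so we may assume that $d\ge8$. Set
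\[
\gamma:=d^{1/3},\qquad R:=d^{2/3},\qquad m:=d-1 .
\]
For $y>0$, let $\Pi_y$ be the Poisson measure $\frac{y\,dx}{\pi(x^2+y^2)}$. Its potential on $\overline\HH$ is $\log|z+iy|$. Write
\[
\cE(\eta):=\int U^\eta d\eta,\qquad\cD(\psi):=\frac1\pi\int_\HH|\nabla\psi|^2 .
\]
Suppose that $\eta$ is a real measure of total mass zero with bounded density with respect to $\Pi_1$. Suppose that $\psi$ is bounded and continuous on $\overline\HH$ and harmonic in $\HH$. Then
\begin{equation}\label{eq:Dirichlet}
\cE(\eta)=-\cD(U^\eta)\le0,\qquad\cE(\eta)\le\cD(\psi)+2\int\psi\,d\eta .
\end{equation}
These standard facts follow by passing to the unit circle, where $\cE(\eta)=-\sum_{l\ne0}|\hat\eta(l)|^2/(2|l|)$ and $\cD(\psi)=2\sum_l|l||\hat\psi(l)|^2$.

We also need the principle of domination \cite[Theorem II.3.2]{ST}. Let $\mu\neq0$ be a positive compactly supported measure of finite energy, and let $Q$ be a polynomial of degree at most the mass of $\mu$. If $\log|Q|\le U^\mu+c$ holds $\mu$-almost everywhere, then it holds on $\C$.

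\subsection{Selection of a point}
The set $K=\{|P'|^{2D}\le L_P^2\}$ is compact. It is a union of at most $3d^2N$ nonoverlapping closed intervals, on each of which $\lambda_P$ is monotone. Discard those of $\sigma_P$-measure at most $d^{-3}$. From each of the others, remove a half-open piece of $\sigma_P$-measure $d^{-3}$ at the end where $\lambda_P$ is smaller. This leaves a compact set $K'$ on which $\lambda_P>0$. Writing $\sigma_P(K')=MN$, we have $\sigma_P(K)\le(M+3/d)N$. It remains to show that
\begin{equation}\label{eq:M}
\log M\le\log\frac\pi2+O(d^{-1/3}\log d).
\end{equation}
We may assume that $1\le M\le2000$.

Let $\nu_0=M^{-1}\sigma_P|_{K'}$, a measure of mass $N$. Choose a point of $K'$ maximizing $\gamma\log\lambda_P-U^{\nu_0}$. After an affine change of parameter, this point is $0$ and $\lambda_P(0)=M$. With $\phi:=U^{\nu_0}-U^{\nu_0}(0)$, we then have
\begin{equation}\label{eq:density}
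\frac{d\nu_0}{dx}\le e^{\phi/\gamma}\ \text{ on }\R,\qquad|P'|\le Me^{\phi/\gamma}\ \text{ on }K'.
\end{equation}
By the construction of $K'$, there is also an interval $I$ of length $d^{-3}/M$, with $0$ as an endpoint, on which $|P'|\le\lambda_P\le M$.

Consider on $\overline\HH$ the function
\[
h_1(z):=\phi(z)+2\gamma\log(|z+iR|/R)+c,
\]
where $c$ is chosen so that $\min_\R h_1=0$. Evaluation at $0$ shows that $c\ge0$. The function $h_1$ is positive and harmonic in $\HH$. Let $x_0$ be a real zero of $h_1$. Then $e^{\phi(x_0)/\gamma}\le R^2/|x_0+iR|^2$. Since $\partial_y\phi$ is $\pi$ times the Poisson integral of $\nu_0$, \eqref{eq:density} implies that
\[
\limsup_{y\to0^+}\frac{h_1(x_0+iy)}y\le\frac{\pi R^2+2\gamma R}{|x_0+iR|^2}.
\]
Harnack's inequality in $\HH$ gives
\[
h_1(iR)\le\frac{x_0^2+(R+y)^2}{Ry}\,h_1(x_0+iy).
\]
Letting $y\to0$, we conclude that $h_1(iR)\le\pi R+2\gamma$.

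Now put $\nu:=\nu_0+2\gamma|I|^{-1}\chi_I\,dx$. The potential of $|I|^{-1}\chi_I\,dx$ equals $\log(|z+iR|/R)+O(\log d)$ on $\overline\HH$. Adding a constant to $U^\nu$, we thus obtain a function $h$ with $h_1\le h\le h_1+C\gamma\log d$ there. In particular, $h\ge\max(\phi,0)$ on $\overline\HH$, and
\begin{equation}\label{eq:h}
|P'|\le Me^{h/\gamma}\ \text{ on }\operatorname{supp}\nu,\qquad H:=h(iR)\le\pi R+C\gamma\log d .
\end{equation}
Observe that $0\le\int\log(|x+iR|/|x|)\,d\nu=H-h(0)\le H$.

\subsection{An energy problem}
Let $\eta$ be a real measure with $|\eta|\le\nu$ and total mass $k\ge0$. By the last observation,
\begin{equation}\label{eq:K}
\begin{split}
\cK(\eta)&:=\iint\log\Big|\frac1x-\frac1{x'}\Big|\,d\eta(x)\,d\eta(x')\\
&\le\cE(\eta-k\Pi_R)-k^2\log2R+2kH .
\end{split}
\end{equation}
For $k=0,\dots,m$, let $\alpha_k$ maximize
\[
\cF(\alpha):=\cK(\alpha)-2(1-\gamma^{-1})\int h\,d\alpha
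\]
among the measures $0\le\alpha\le\nu$ of mass $k$. A maximizer exists: the densities form a weakly compact subset of $L^2(\operatorname{supp}\nu,dx)$, and the kernel is square integrable. For $k\ge1$, set
\[
V_k(x):=U^{\alpha_k}(x)-U^{\alpha_k}(0)-k\log|x|-(1-\gamma^{-1})h(x).
\]
The first variation shows that $\alpha_k$ maximizes $\int V_k\,d\alpha$ in the same class. So there is $\ell_k\in\R$ such that $V_k\ge\ell_k$ holds $\alpha_k$-a.e.\ and $V_k\le\ell_k$ holds $(\nu-\alpha_k)$-a.e. It follows from this, \eqref{eq:K}, and \eqref{eq:Dirichlet} that
\begin{equation}\label{eq:step}
\begin{split}
\cF(\alpha_{k-1})-\cF(\alpha_k)&=2\int V_k\,d(\alpha_{k-1}-\alpha_k)+\cK(\alpha_k-\alpha_{k-1})\\
&\le-2\ell_k+2H .
\end{split}
\end{equation}

Let $Q_k$ and $c_k$ be as in \eqref{eq:GS}, for $v=P'$ and $t=0$. By \eqref{eq:h}, for $(\nu-\alpha_k)$-a.e.\ $x$,
\[
\log\frac{|Q_k(x)|}{M|x|^k}\le\ell_k+h(x)-U^{\alpha_k}(x)+U^{\alpha_k}(0).
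\]
The right side is a constant plus $U^{\nu-\alpha_k}$. The mass of $\nu-\alpha_k$ exceeds the degree of the polynomial $Q_k/x^k$. By domination the inequality holds at $0$, so $\log(c_k/M)\le\ell_k+H$. We also have $c_0\le M$ and $|L_P(0)|=M^D$. Summing \eqref{eq:step} and using \eqref{eq:GS}, we arrive at
\begin{equation}\label{eq:reduced}
D'\log M\le\sum_{k=1}^m\log k!+\tfrac12\cF(\alpha_m)+2mH .
\end{equation}

\subsection{Comparison with a model}
For $s>0$, let $\beta_s$ be the distribution of $s/\cos\vartheta$, with $\vartheta$ uniform in $(0,\pi)$. Let $g(w)=\log|w+\sqrt{w^2-1}|$ be the Green function of $\C\setminus[-1,1]$ with pole at infinity. Then $0\le g(w)\le|w|$, and
\[
U^{\beta_s}(\zeta)=\log|\zeta|+g(s/\zeta),\qquad\int_\R g(s/x)\,dx=\pi s,
\]
\[
\int U^{\beta_s}d\beta_{s'}=\log(2\max\{s,s'\}).
\]
The measure $\beta:=\int_0^m\beta_s\,ds$ has mass $m$ and density
\[
\tfrac1\pi\Big(1-\sqrt{(1-m^2/x^2)_+}\Big)\le\tfrac1\pi .
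\]
With $\Psi(\zeta):=U^\beta(\zeta)-m\log|\zeta|$, the preceding identities give
\[
0\le\Psi(\zeta)\le\frac{m^2}{2|\zeta|},\qquad\frac1\pi\int_\R\Psi=\frac{m^2}2,\qquad\cE(\beta)=m^2\big(\log2m-\tfrac12\big).
\]
The bound on the density implies that $\partial_y\Psi\le1$ in $\HH$. Use this when $0\le y\le m$, and use $\Psi\le y/2$ when $y>m$. In both cases,
\begin{equation}\label{eq:Psi}
\Psi(x+iy)-(1-\gamma^{-1})y\le\Psi(x)+m/\gamma .
\end{equation}

Define $\varphi(z):=i\int\log(z-x)\,d\nu(x)+c'$, with $c'\in\C$ chosen so that $\varphi(iR)=iH$. Then $\varphi$ is continuous on $\overline\HH$ and $\Im\varphi=h$. Since $\Re\varphi'>0$ in the convex set $\HH$, the map $\varphi:\HH\to\HH$ is injective. On the real line, $\Re\varphi$ differs by a constant from $\pi\nu((-\infty,x])$. It therefore pushes $\nu$ forward to $dx/\pi$ on an interval. As $\alpha_m\le\nu$, \eqref{eq:Psi} yields
\begin{equation}\label{eq:boundary}
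\int\big[\Psi\circ\varphi-(1-\gamma^{-1})h\big]\,d\alpha_m\le\frac{m^2}2+\frac{m^2}\gamma .
\end{equation}

Let $\psi_0:=U^{\beta-m\Pi_H}$ and $\psi:=\psi_0\circ\varphi$. These functions are bounded and continuous on $\overline\HH$ and harmonic in $\HH$, and $\psi_0\le\Psi$. By the injectivity of $\varphi$ and the Poisson formula,
\begin{align*}
\cD(\psi)&\le\cD(\psi_0)=-\cE(\beta)+2mU^\beta(iH)-m^2\log2H,\\
\int\psi\,d\Pi_R&=\psi_0(iH)=U^\beta(iH)-m\log2H .
\end{align*}
Hence \eqref{eq:Dirichlet} gives
\[
\cE(\alpha_m-m\Pi_R)\le m^2\log2H-\cE(\beta)+2\int\Psi\circ\varphi\,d\alpha_m .
\]
Together with \eqref{eq:K} and \eqref{eq:boundary}, this shows that
\[
\cF(\alpha_m)\le m^2\Big(\log\frac H{2mR}+\frac32+\frac2\gamma\Big)+2mH .
\]
Insert this in \eqref{eq:reduced}. We have $\sum_{k\le m}\log k!=\frac{m^2}2(\log m-\frac32)+O(m\log m)$, $D'\ge m^2/2$, and $M\ge1$. Thus
\[
\log M\le\log\frac H{2R}+O\Big(\frac1\gamma+\frac{H+\log m}m\Big).
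\]
By \eqref{eq:h} and the choice of $\gamma$ and $R$, this proves \eqref{eq:M}. \qed

\section{The proof of Theorem \ref{thm:moment}}

\subsection{A converse to \eqref{eq:testing}}
We first show that for every $P$,
\begin{equation}\label{eq:converse}
\|T_P\|_{L^{p_d}\to L^{q_d}}^{p_d}\ge d^{-1}\cA(P)^{p_d-1}.
\end{equation}
Let $\mathbb B$ be the open unit ball, $\mathsf v_d$ its volume, $g=\chi_{\delta\mathbb B}$, and $s=p_d'-1=1/(p_d-1)$. Then
\[
\|T_P^*g\|_{p_d'}^{p_d'}=\delta^d\int_\R\int_{\mathbb B}T_P^*g(\delta\xi-P(t))^s\,d\xi\,d\sigma_P(t).
\]
When $P'(t)\ne0$, let $\ell_t(\xi)$ be the length of the chord of $\mathbb B$ through $\xi$ parallel to $P'(t)$. By Fatou's lemma,
\[
\liminf_{\delta\to0}\delta^{-1}T_P^*g(\delta\xi-P(t))\ge\frac{\lambda_P(t)\ell_t(\xi)}{|P'(t)|}.
\]
Since $\int_{\mathbb B}\ell_t^{-1}=\mathsf v_{d-1}$, Jensen's inequality gives $\int_{\mathbb B}\ell_t^s\ge\mathsf v_d(\mathsf v_d/\mathsf v_{d-1})^s$. Also $\|g\|_{q_d'}^{p_d'}=(\mathsf v_d\delta^d)^{1+s/d}$. A second use of Fatou's lemma yields
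\[
\|T_P\|_{L^{p_d}\to L^{q_d}}^{p_d'}\ge\big(\mathsf v_d^{1-1/d}/\mathsf v_{d-1}\big)^s\int\lambda_P^{p_d'}|P'|^{-s}\,dt .
\]
Now $\mathsf v_d\ge2\mathsf v_{d-1}/d$ and $\mathsf v_d\le2^d$. Replacing $P$ by $AP$ and taking the supremum over $A$ proves \eqref{eq:converse}.

\subsection{The endpoint}
Let $P(t)=(t,\dots,t^d)$ and $v(t)=(1,t,\dots,t^{d-1})$. Then $\lambda_P$ is a constant $\lambda$ and $T_P=\lambda S$. Moreover $P'=(d!)^{1/d}A_0v$ for some $A_0\in SL_d(\R)$. Hence
\[
\cA(P)^{p_d-1}=\lambda^{p_d}(d!)^{-1/d}a^{p_d-1},\qquad a:=\sup_{A\in SL_d(\R)}\int|Av|^{-2/(d-1)}dt .
\]
By \eqref{eq:testing} and \eqref{eq:converse}, it suffices to show that $2\pi d^{-1/(d-1)}\le a\le2\pi$.

Fix $A$, and write $|Av|^{-2/(d-1)}=Z\rho$, where $\rho$ is a probability density. Hadamard's inequality states that
\begin{equation}\label{eq:Hadamard}
\prod_{i<j}|t_i-t_j|\le\prod_{j=1}^d|Av(t_j)|.
\end{equation}
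Take logarithms and integrate against $\prod_j\rho(t_j)$ to get
\[
\log Z\le-\iint\log|t-t'|\,\rho(t)\rho(t')\,dt\,dt'-\int\rho\log\rho .
\]
The sharp logarithmic Hardy--Littlewood--Sobolev inequality on $\R$, due to Carlen and Loss \cite{CL} and Beckner \cite{Be}, bounds the right side by $\log2\pi$. It holds for every probability density with $\rho\log\rho$ and $\rho\log(1+t^2)$ integrable, and our $\rho$ is comparable to $(1+t^2)^{-1}$. So $a\le2\pi$.

Next, define a complex matrix $B$ by
\[
Bv(t)=2^{-(d-1)/2}\big((1+it)^k(1-it)^{d-1-k}\big)_{k=0}^{d-1}.
\]
Comparing Vandermonde determinants shows that $|\det B|=1$. By concavity of $\det^{1/d}$, we have $\det\Re(B^*B)\ge1$. So some $A\in SL_d(\R)$ satisfies
\[
|Av(t)|^2\le|Bv(t)|^2=d\Big(\frac{1+t^2}2\Big)^{d-1}.
\]
This gives $a\ge2\pi d^{-1/(d-1)}$.

\subsection{Fixed exponents}
By a theorem of P\'olya, a monic polynomial of degree $k$ attains modulus at least $(|J|/4)^k$ on any nonempty compact set $J\subset\R$; see \cite[Chapter 5]{Ran}. Take $J=\{|Av|\le s\}$ and choose $t_1,\dots,t_d\in J$ successively. Then \eqref{eq:Hadamard} gives $(|J|/4)^{D'}\le s^d$. Thus \eqref{eq:sub} holds with $\Gamma^{p_d-1}=4^{p_d-1}\lambda^{p_d}(d!)^{-1/d}$. By \eqref{eq:B} and \eqref{eq:Calderon}, $\limsup_{d\to\infty}\|S\|_{L^p\to L^q}\le4$.

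Finally, the Chebyshev polynomials of degrees $1,\dots,d$ parametrize an affine image of the moment curve. Its affine arclength density is $2^{D'/D}\lambda$. Applying \eqref{eq:box} to this curve, we get $\|S\|_{L^p\to L^q}\ge2^{1+D'/D}\theta_d$, which tends to $4$. \qed

\end{document}
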